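\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,a4,enumerate,theorem}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\Ss}{{\mathbb{S}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cR}{{\cal R}}
\newcommand{\bfe}{{\bf e}}
\newcommand{\bfu}{{\bf u}}
\newcommand{\bfw}{{\bf w}}
\newcommand{\bfG}{{\bf G}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\mean}[1]{\langle #1 \rangle}
\newcommand{\nobf}{\noindent\bf}
\newcommand{\qed}{\hfill$\blacksquare$\par\medskip}

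\begin{document}
\title{The homotopy of spaces \\ of free isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth map from a closed $n$-manifold to $\RR^q$ is free
if its first and second partial derivatives are everywhere linearly independent;
this requires $q \ge n(n+3)/2$.
M.~G\"unther showed that strictly short free embeddings
can be approximated by isometric embeddings if $q \ge n(n+3)/2+5$,
and M.~Gromov proved the $h$-principle for free isometric immersions
if $q \ge (n+2)(n+3)/2$.
We prove that for $n \ge 2$ the isometry condition needs no extra dimensions.
For every $q$, the approximation can be made by free isometric embeddings,
and the map taking a free map to its induced metric is a Serre fibration.
In particular, every closed Riemannian surface
has a free isometric embedding in $\RR^5$.
\end{abstract}

\section{Introduction}

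\footnote{2020 {\em Mathematics Subject Classification}.
Primary 53C42, 58D10; Secondary 57R42.
{\em Keywords and phrases} Free maps, isometric embeddings,
$h$-principle, locally convex curves.}

Let $M$ be a closed manifold of dimension $n$.
A smooth map $f: M \to \RR^q$ is called {\sl free}
if the partial derivatives $f_\alpha$ and $f_{\alpha\beta}$, $\alpha \le \beta$,
are linearly independent at every point.
Then $q$ is at least the {\sl critical dimension} $q_n = n(n+3)/2$.
Let $\cF$ be the space of free maps $M \to \RR^q$,
$\cE \subset \cF$ the space of free embeddings
and $\cM$ the space of Riemannian metrics on $M$,
all with the $C^\infty$ topology.
J.~Nash \cite{Nash2} showed that the map
\[ Q: \cF \to \cM, \qquad Q(f) = df \cdot df, \]
is open.
Its fibre $\cF_g = Q^{-1}(g)$ is the space of
{\sl free isometric immersions} of $(M,g)$; set $\cE_g = \cE \cap \cF_g$.
Nash's perturbation theorem holds for all $q \ge q_n$,
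but it does not say which metrics are attained
or what the fibres look like.

Answers are known when there is room to spare.
M.~Gromov (\cite{Gromov1}, 3.1.7) proved the $h$-principle
for free isometric immersions for $q \ge q_n + n + 3$.
Call $f$ {\sl strictly short} if $g - Q(f)$ is positive definite.
M.~G\"unther (\cite{Gunther2}, \cite{Gunther3}) proved that for $q \ge q_n+5$
every strictly short free embedding
is a uniform limit of smooth isometric embeddings.
As far as we know, the range $q_n \le q \le q_n+4$ has remained open
(see \cite{Gromov2} for a survey of this circle of problems).
Lower dimensions have been reached by giving up one of the two conditions.
Without freeness, closed surfaces have isometric immersions in $\RR^5$
(\cite{Gromov1}, 3.2.4) and, by a recent preprint, in $\RR^4$ (\cite{OpenAI}).
Without a prescribed metric, free maps satisfy the $h$-principle
for $q > q_n$ (\cite{GE}), and new examples with $q = q_n$
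were found in \cite{DeLeo1}, \cite{DeLeo2} and \cite{Trinh}.
We keep both conditions and assume nothing about $q$.

\begin{theo}
\label{theo:main}
For $n \ge 2$ and any $q$,
the maps $Q: \cF \to \cM$ and $Q: \cE \to \cM$ are Serre fibrations.
For every $g \in \cM$, the inclusions $\cF_g \subset \cF$ and
$\cE_g \subset \cE$ are weak homotopy equivalences.
\end{theo}

\begin{theo}
\label{theo:dense}
Let $n \ge 2$, $g \in \cM$ and $\eta > 0$.
If $f \in \cF$ is strictly short then there exists a path $f_t \in \cF$,
$t \in [0,1]$, with $f_0 = f$, $Q(f_1) = g$ and $|f_t - f| < \eta$.
If $f \in \cE$ then the path can be taken in $\cE$.
\end{theo}

Thus a manifold with one free map to $\RR^q$ has a free isometric embedding
in $\RR^q$ for each of its metrics.
Concrete consequences are collected in Theorem \ref{theo:coro}.

The method comes from the study of locally convex curves,
which in the plane are the free maps with $n = 1$ and $q = q_1$.
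J.~A.~Little \cite{Little} noticed that a locally convex curve in $\Ss^2$
with a loop can be given more loops.
N.~C.~Saldanha \cite{Saldanha} does this in families:
loops are inserted at locally chosen places,
switched on by cut-off functions
and then spread along the curve in its moving frame.
From then on the loops alone decide the sign of
$\det(\gamma,\gamma',\gamma'')$,
and the curve which carries them may be deformed as a mere immersion.
(For a related use of Little's loops, see \cite{CPP}.)
We apply this idea to the determinant which defines freeness.
The metric is increased by a version of Nash's twist, which may destroy freeness,
and the twist is performed underneath a layer of much finer ``loops''.
These are doubly periodic oscillations
which restore the sign of the determinant and preserve Gauss's equation.

Section \ref{sect:previous} collects the results we borrow.
The loops are constructed in Section \ref{sect:loops}.
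In Section \ref{sect:twists} we modify Nash's twist
so that only one second derivative is out of control,
and in Section \ref{sect:approx} we make it isometric to arbitrarily high order.
In Section \ref{sect:spread} the loops are spread over the twisted map.
The theorems are deduced in Section \ref{sect:main},
and Section \ref{sect:final} comments on the hypotheses.

\section{Previous results}
\label{sect:previous}

Throughout, $K$ is a compact metric space of parameters $p$.
A function on the product of $K$ and a manifold is called {\it smooth}
if its derivatives of all orders along the manifold exist
and are jointly continuous.
Cut-off functions and partitions of unity exist in this class.
We never differentiate in $p$ and usually omit it;
all estimates are uniform in $p$.
We need the first two results below with parameters,
and the second one with a scale, so we include proofs.

\begin{prop}[\cite{Nash1}]
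\label{prop:nash}
Any continuous map $h: K \to \cM$ is a finite sum of terms $a^2 dz_1^2$,
where, for each term, $(z_1, \ldots, z_n)$ are coordinates
on an open set $\Omega \subset M$
and $a \ge 0$ is smooth with compact support in $K \times \Omega$.
\end{prop}

{\nobf Proof: }
A positive definite form on $\RR^n$ can be written as $\sum l_k^2$,
where the $l_k$ are linear and their squares are a basis of the quadratic forms:
this is true of one such form, and $GL_n$ acts transitively.
Near any point of $K \times M$ we therefore have $h = \sum c_k \, dl_k^2$,
with $c_k > 0$ smooth and $l_k$ linear in local coordinates.
Multiply by a finite partition of unity
of the form $\sum \chi_j^2 = 1$, $\chi_j \ge 0$.
\qed

Fix an auxiliary metric on $M$, with connection $\nabla$ and
rough Laplacian $\Delta$.
For a $1$-form $w$, let
$(\Sym w)_{\alpha\beta} = \nabla_\alpha w_\beta + \nabla_\beta w_\alpha$.
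A map $f$ is free if and only if the bundle map
\[ J_f: M \times \RR^q \to T^\ast M \oplus S^2T^\ast M, \qquad
J_f v = (df \cdot v, \nabla^2 f \cdot v), \]
is onto; it then has the right inverse $J_f^+ = J_f^\ast (J_f J_f^\ast)^{-1}$.
We have
\begin{equation}
\label{eq:perturb}
Q(f+v) - Q(f) = \Sym(df \cdot v) - 2 \nabla^2 f \cdot v + dv \cdot dv,
\end{equation}
so that $v = J_f^+(0,-h/2)$ solves the linearized equation
$f_\alpha \cdot v_\beta + f_\beta \cdot v_\alpha = h_{\alpha\beta}$.
For $\lambda \ge 1$, define H\"older norms at scale $1/\lambda$ by
\[ |T|_r = \sum_{j \le r} \lambda^{-j} \sup |\nabla^j T|
+ \lambda^{-r-1/2} [\nabla^r T]_{1/2}. \]

\begin{prop}[\cite{Gunther1}]
\label{prop:gunther}
There exist positive constants $\lambda_0$, $\delta_0$, $C_0$,
depending only on $q$ and the auxiliary metric, with the following property.
Let $f: K \to \cF$ be continuous and
let $h$ be a smooth family of symmetric tensors. Assume that
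\[ \lambda \ge \lambda_0, \qquad |J_f^+|_2 \le \Lambda, \qquad
|h|_2 \le \rho, \qquad \lambda^2 \Lambda^2 \rho \le \delta_0. \]
Then there exists a smooth family $v$ with $|v|_2 \le C_0 \Lambda \rho$
such that $f+v$ is free and $Q(f+v) = Q(f) + h$.
Also, $v = 0$ for those $p$ for which $h = 0$.
\end{prop}

{\nobf Proof: }
Let $A = \lambda^2 - \Delta$.
The maximum principle and Schauder estimates on balls of radius comparable
to $1/\lambda$ give $|A^{-1}T|_2 \le C \lambda^{-2} |T|_0$,
with $C$ independent of $\lambda$.
The commutator $[\Delta,\Sym]$ has order one.
G\"unther's observation is that third derivatives cancel in
\[ \cR(v) = \Delta(dv \cdot dv) - \Sym(\Delta v \cdot dv), \]
which is therefore a quadratic form in $(dv, \nabla^2 v)$.
For $Y = (w,k)$ and $v = J_f^+ Y$, consider the system
\begin{equation}
\label{eq:system}
Aw = \Delta v \cdot dv, \qquad
A(2k+h) = \lambda^2 \, dv \cdot dv - \cR(v) - [\Delta,\Sym] w.
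\end{equation}
By (\ref{eq:perturb}), a smooth solution satisfies
$A(Q(f+v) - Q(f) - h) = 0$ and hence $Q(f+v) = Q(f) + h$.

Applying $A^{-1}$, write (\ref{eq:system}) as $Y = (0,-h/2) + LY + B(Y,Y)$,
with $L$ linear, $B$ bilinear and
\[ |LY|_2 \le C \lambda^{-1} |Y|_2, \qquad
|B(Y,Y')|_2 \le C \lambda^2 \Lambda^2 |Y|_2 |Y'|_2. \]
For large $\lambda_0$ and small $\delta_0$
the right hand side is a contraction of the ball $|Y|_2 \le \rho$.
The fixed point is continuous in $p$, and is zero if $h = 0$.
We have $|v|_2 \le C\Lambda\rho$ and
$(|dv| + |\nabla^2 v|) \, |J_f^+| \le C \delta_0$ pointwise.
It follows that $J_{f+v} J_f^+$ is close to the identity, so that $f+v$ is free.
It also follows that the linearization of (\ref{eq:system}) at $Y$
has principal part close to $-\Delta$.
By elliptic regularity $Y$ is smooth,
with bounds in each $C^r$ which are locally uniform in $p$.
By interpolation it is continuous in $p$ in the $C^\infty$ topology.
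\qed

The next proposition is used only for the applications
in Theorem \ref{theo:coro}.

\begin{prop}
\label{prop:free}
\begin{enumerate}[(a)]
\item{(\cite{GE}; \cite{Gromov1}, 1.1.4 and 2.4)
If $q > q_n$ then $f \mapsto J_f$ is a weak homotopy equivalence from $\cF$
to the space of surjective bundle maps
$M \times \RR^q \to T^\ast M \oplus S^2 T^\ast M$.}
\item{Free maps $M \to \RR^{q_n}$ exist if $M$ is a sphere or a real projective
space (the Veronese map $x \mapsto x x^\top$),
and also if $M$ is a closed surface or a torus of dimension at most $5$
(\cite{DeLeo1}).}
\end{enumerate}
\end{prop}

\section{Loops}
\label{sect:loops}

Let $\Ss^1 = \RR/2\pi\ZZ$ and $\TT^2 = \Ss^1 \times \Ss^1$,
with coordinates $x, y$; write $\partial_1 = \partial_x$,
$\partial_2 = \partial_y$ and $\partial^2 u = (u_{xx}, u_{xy}, u_{yy})$.
A {\it triple} is a $3 \times 3$ matrix
with columns $C = (C_{11}, C_{12}, C_{22})$; set $C_{21} = C_{12}$ and
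\[ \kappa(C) = C_{11} \cdot C_{22} - |C_{12}|^2. \]
We use the same formula when the entries $C_{\alpha\beta}$ are scalars.
One should think of $C$ as the second fundamental form of a surface in $\RR^5$:
the curvature is $\kappa(C)$, and the surface is free where $\det C \ne 0$.
We work near the singular triple $C^0 = (e_1, 0, e_2)$ and look for
periodic $u$ such that $C + \partial^2 u$
has positive determinant and the same curvature as $C$.

There is no obstruction from the average of the determinant,
because $\det \partial^2 u$ is not a null Lagrangian.
This was observed by Ball, Currie and Olver \cite{BCO};
the interaction of three waves behind it
also underlies \v{S}ver\'ak's example \cite{Sverak}.
We need positivity at every point.

\begin{lemma}
\label{lemma:model}
There exist smooth $\varphi, \psi: \TT^2 \to \RR$
with $\varphi_{yy} + \psi_{xx} = 0$ and the following property.
Let $\chi^0$ be the solution with mean zero of
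\[ \chi^0_{xx} + \chi^0_{yy} =
- \kappa(\partial^2 \varphi) - \kappa(\partial^2 \psi), \]
and let $\Phi = \delta\varphi + \delta^2 \chi^0 + O(\delta^3)$,
$\Psi = \delta\psi + \delta^2 \chi^0 + O(\delta^3)$ in $C^2$.
Then for each sufficiently small $\delta > 0$
there exists a smooth $H: \TT^2 \to \RR$ with
\[ \det \begin{pmatrix}
1 + \Phi_{xx} & \Phi_{xy} & \Phi_{yy} \\
\Psi_{xx} & \Psi_{xy} & 1 + \Psi_{yy} \\
H_{xx} & H_{xy} & H_{yy} \end{pmatrix} > 0. \]
\end{lemma}

{\nobf Proof: }
Consider the closed plane curves
\[ Z_k(x) = (4\rho_k + i\rho_k') \, e^{4ix}, \qquad
\rho_1 = 1 + 2\cos 3x, \qquad \rho_2 = \sin 3x. \]
Since $Z_k' = i(\rho_k'' + 16\rho_k) e^{4ix}$, we have $Z_2' = \mu' Z_1'$,
where $\mu(x)$ is the function of period $2\pi/3$ and mean zero with
\[ \mu' = \frac{7 \sin 3x}{16 + 14\cos 3x}. \]
Also,
\begin{equation}
\label{eq:wronskian}
\im(\bar Z_1 Z_2) = 4(\rho_1\rho_2' - \rho_1'\rho_2) = 12(2 + \cos 3x).
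\end{equation}
Only the frequencies $1$, $4$, $7$ occur in $Z_1$ and $Z_2$.
Let $Z_0$ be the primitive of $Z_1$ with mean zero and set
\[ \varphi = \re(Z_1' e^{iy}), \qquad \psi = \re(Z_0 e^{iy}), \qquad
\zeta = \re(Z_2 e^{iy}). \]
Then $\varphi_{yy} + \psi_{xx} = 0$, $\zeta_x = \mu'\varphi$
and $\zeta_{yy} = -\zeta$.

Take $H = H^{(0)}(x) + \delta H^{(1)} + \delta^2 H^{(2)}$,
where $H^{(0)}_{xx} = \mu$ and $H^{(1)} = \mu\varphi - \zeta$.
Thus $H^{(1)}_x = \mu\varphi_x$ and $H^{(1)}_{yy} = \mu\varphi_{yy} + \zeta$.
Expand the determinant along the last row.
The constant term is zero, and so is the coefficient
$\mu\varphi_{xy} - H^{(1)}_{xy}$ of $\delta$.
The coefficient of $\delta^2$ is
\begin{gather*}
\mu(\chi^0_{xy} + \varphi_{xy}\psi_{yy} - \varphi_{yy}\psi_{xy})
+ H^{(1)}_{xx}\varphi_{xy} - H^{(1)}_{xy}(\varphi_{xx} + \psi_{yy})
+ H^{(1)}_{yy}\psi_{xy} - H^{(2)}_{xy} \\
= R - H^{(2)}_{xy}, \qquad
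R = \mu\chi^0_{xy} + \mu'\varphi_x\varphi_{xy} + \zeta\psi_{xy}.
\end{gather*}
The first two terms of $R$ are derivatives in $y$.
By (\ref{eq:wronskian}), the mean of $R$ in $y$ is therefore
$\frac12 \im(\bar Z_1 Z_2) = 6(2 + \cos 3x)$.

Every Fourier mode $e^{i(jx+ly)}$ of $\varphi$, $\psi$, $\zeta$ and $\mu$
satisfies $j \equiv l \pmod 3$.
The same is then true of $\chi^0$ and $R$, where $l \in \{0, \pm 2\}$.
Hence the modes of $R$ with $l \ne 0$ also have $j \ne 0$,
and we can solve $H^{(2)}_{xy} = R - 6(2 + \cos 3x)$ on $\TT^2$.
The determinant is now $6\delta^2(2 + \cos 3x) + O(\delta^3)$.
\qed

The curve $Z_1$ is locally convex and has loops.
They allow its support function $4\rho_1$ to change sign,
and this is essential: otherwise a positive Wronskian in (\ref{eq:wronskian})
would make the periodic function $\rho_2/\rho_1$ strictly increasing.

For $u: \TT^2 \to \RR^3$ and $w = (w_1,w_2): \TT^2 \to \RR^2$,
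define the (von K\'arm\'an) strain
\begin{equation}
\label{eq:strain}
S_C(u,w)_{\alpha\beta} =
\partial_\alpha u \cdot \partial_\beta u - 2 u \cdot C_{\alpha\beta}
+ \partial_\alpha w_\beta + \partial_\beta w_\alpha,
\qquad \alpha, \beta \in \{1,2\}.
\end{equation}
It is the leading change in the metric caused by a fine normal oscillation $u$
and a tangential oscillation $w$.
In the next lemma the parameter $t$ switches the loops on.

\begin{lemma}
\label{lemma:loops}
There exist an open neighborhood $\cU$ of $C^0$, a constant $c_0 > 0$,
maps $u: \TT^2 \to \RR^3$, $w: \TT^2 \to \RR^2$
and a symmetric $2 \times 2$ matrix $G$ independent of $(x,y)$,
with $u$, $w$, $G$ depending smoothly on $(C,t) \in \cU \times [0,1]$
and vanishing for $t = 0$, such that:
\begin{enumerate}[(a)]
\item{$S_C(u,w) = G$ and $G_{22} = 0$;}
\item{if $\det C > 0$ then $\det(C + \partial^2 u) \ge \frac12 \det C$;}
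\item{if $t = 1$ then $\det(C + \partial^2 u) \ge c_0$,
whatever the sign of $\det C$.}
\end{enumerate}
\end{lemma}

{\nobf Proof: }
Take $\varphi$, $\psi$ from Lemma \ref{lemma:model} and set
\[ u = \Phi \, C_{11} + \Psi \, C_{22} + \tilde H e_3, \qquad
\Phi = \delta\varphi + \chi, \qquad \Psi = \delta\psi + \chi. \]
We solve Gauss's equation
\begin{equation}
\label{eq:gauss}
\kappa(C + \partial^2 u) - \kappa(C) = 0
\end{equation}
for $\chi \in C^{2,1/2}(\TT^2)$ with mean zero.
Integration by parts shows that the left hand side always has mean zero.
At $C = C^0$, $\delta = 0$, $\tilde H = \chi = 0$
its derivative in $\chi$ is the Laplacian of $\TT^2$.
The implicit function theorem gives a solution $\chi(C,\delta,\tilde H)$
for $(C,\delta,\tilde H)$ in a ball around $(C^0,0,0)$
in $\RR^9 \times \RR \times C^{2,1/2}$, with $\chi(C,0,0) = 0$.
Take the ball so small that the linearized equation
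remains elliptic and invertible and that
\[ m = (1 + \Phi_{xx})(1 + \Psi_{yy}) - \Phi_{yy}\Psi_{xx} \]
lies between $1/2$ and $2$.

For $C = C^0$ and $\tilde H = 0$, equation (\ref{eq:gauss}) reads
$\chi_{xx} + \chi_{yy} + \kappa(\partial^2\Phi) + \kappa(\partial^2\Psi) = 0$,
so that $\chi = \delta^2\chi^0 + O(\delta^3)$.
Fix a small $\delta_1 > 0$ and the function $H$
which Lemma \ref{lemma:model} provides for $\delta = \delta_1$.
From now on $\tilde H = \tau H$, with $\tau$ small.
By elliptic regularity, and the implicit function theorem in each $C^{r,1/2}$,
$\chi$ is a smooth function of $(C,\delta,\tau,x,y)$.
Linearity of the determinant in its last row gives
\[ \det(C + \partial^2 u) = m \det C + \tau L, \]
where $L$ is the determinant of the matrix $C + \partial^2 u$
with its last row replaced by $\partial^2 H$.
We know that $L > 0$ at $(C,\delta,\tau) = (C^0,\delta_1,0)$.
There are therefore $c_1, \tau_1 > 0$ such that $L \ge c_1$
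for $\delta = \delta_1$, $0 \le \tau \le \tau_1$ and $C$ near $C^0$.
Shrink the neighborhood so that also $|\det C| \le \tau_1 c_1/4$.
As $t$ runs from $0$ to $1$, let $(\delta,\tau)$ move smoothly
along the segment from $(0,0)$ to $(\delta_1,0)$, stop,
and move along the segment to $(\delta_1,\tau_1)$.
Then $\tau L \ge 0$ throughout, which gives (b),
and (c) holds with $c_0 = \tau_1 c_1/2$.

For $S = S_C(u,0)$, direct differentiation gives
\[ \partial_y^2 S_{11} - 2\partial_x\partial_y S_{12} + \partial_x^2 S_{22}
= -2\left( \kappa(C + \partial^2 u) - \kappa(C) \right) = 0. \]
Thus the Fourier coefficient of $S$ at $(j,l) \ne 0$ is a quadratic form
vanishing at $(l,-j)$, and so is divisible by $j\,dx + l\,dy$.
The quotients define a smooth $w$ with mean zero, linear in $S$,
for which $S_C(u,w)$ is a constant $G$.
Finally, add to $u$ the constant multiple of $C_{22}$ which makes $G_{22} = 0$.
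This proves (a) and does not affect (b) or (c).
\qed

\section{Twists}
\label{sect:twists}

In this section and the next two, $n \ge 2$ and the following data are fixed:
a continuous map $f: K \to \cF$, a closed set $K_0 \subset K$,
coordinates $z = (z_1, \ldots, z_n)$ on an open set $\Omega \subset M$
and a smooth function $a \ge 0$ with compact support
$\Sigma \subset (K \smallsetminus K_0) \times \Omega$.
The aim is to realize the metric
\[ g = Q(f) + a^2 dz_1^2. \]
Greek indices run from $1$ to $n$, while $i$ and $j$ run from $2$ to $n$.
Brackets $\mean{\cdot}$ denote the mean over a new variable $\theta \in \Ss^1$.

Over $K \times \Omega$, let $\cO$ be the span of all
$f_\alpha$ and $f_{\alpha\beta}$,
let $T$ be the span of the $f_i$ and $f_{ij}$, and let $E = \cO \cap T^\perp$.
Let $\Pi: \RR^q \to E$ be the orthogonal projection.
Set $\bar\gamma = \Pi f_1$ and let $b_\alpha$ be the component
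of $\Pi f_{1\alpha}$ orthogonal to $\bar\gamma$.
Since $f$ is free, $\bar\gamma, b_1, \ldots, b_n$ is a basis of $E$;
it orients $E$.
Let $\nu_1, \nu_2$ be obtained from $b_1, b_2$ by the Gram--Schmidt process.
These vectors are normal to $f$, and Nash's twist (\cite{Nash1})
corresponds to the family of circles
\[ \gamma^0 = \bar\gamma + a(\nu_1 \cos\theta + \nu_2 \sin\theta). \]

\begin{defin}
\label{defin:twist}
A {\rm twist} is a smooth function $\gamma(z,\theta) \in E_z$ with
\[ \mean{\gamma} = \bar\gamma, \qquad |\gamma|^2 = |\bar\gamma|^2 + a^2, \]
which equals $\gamma^0$ on $\{a \le a_0\}$ for some $a_0 > 0$.
Write $X = \gamma - \bar\gamma$ and $d_i = \Pi(f_{1i} + X_i)$,
where $X_i = \partial X/\partial z_i$.
The twist is {\rm regular} if $\gamma, d_2, \ldots, d_n$
are linearly independent everywhere.
\end{defin}

Let $\Pi_\gamma$ be the orthogonal projection of $E$ onto $E \cap \gamma^\perp$.
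Where $a > 0$, the operator $\mean{\Pi_\gamma}$ is positive definite.
Otherwise $\gamma(z,\cdot)$ would lie on a line through the origin;
having constant length it would equal its mean, forcing $a = 0$.

The next lemma is proved by convex integration (\cite{Gromov1}, 2.4),
with explicit corrugations in the manner of \cite{Theilliere}.
The only unusual point is that the mean must be preserved exactly.

\begin{lemma}
\label{lemma:regular}
There exist regular twists uniformly as close to $\gamma^0$ as desired.
\end{lemma}

{\nobf Proof: }
We show by induction on $k = 1, \ldots, n$ that there are twists
arbitrarily close to $\gamma^0$ for which
$\gamma, d_2, \ldots, d_k, b_{k+1}, \ldots, b_n$ are independent.
For $k = 1$ take $\gamma^0$.
Let $k \ge 2$ and let $\gamma$ have this property for $k-1$.
The vectors
\[ \gamma, d_2, \ldots, d_{k-1}, b_{k+1}, \ldots, b_n \]
have a plane as orthogonal complement in $E$.
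Let $e$ be the unit vector along the projection of $b_k$ on this plane;
use the orientation to complete it to a smooth orthonormal frame $e, e'$
of the plane.

Since $a \ge 0$, its differential vanishes on $\{a = 0\}$.
There $d_k - b_k$ is a multiple of $\gamma$, so that $d_k \cdot e > 0$.
By compactness of $\Sigma$ there is $a_1 > 0$
such that $d_k \cdot e > 0$ on $\{a \le 3a_1\}$.
Fix $c > 2 \sup_\Sigma |d_k|$.
For $l = 1, 2$, let $r_l \ge 0$ be a smooth function of $a$
which is $0$ for $a \le l a_1$ and $c$ for $a \ge (l+1)a_1$. Set
\[ \Xi(z,\theta,s) = r_1 \, e' \sin s - \tfrac12 r_2 \, e \sin 2s. \]
The components of $d_k + \partial_s \Xi$ along $e$ and $e'$ are
\[ d_k \cdot e - r_2 \cos 2s, \qquad d_k \cdot e' + r_1 \cos s. \]
They never vanish together.
Indeed, for $a \le 2a_1$ the first is positive.
If $a \ge 2a_1$ and the second is zero then $|\cos s| < 1/2$,
so $\cos 2s < -1/2$ and the first is at least $d_k \cdot e + r_2/2 > 0$.

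For a large integer $N$ and small $v \in E_z$, let
\[ \gamma_{N,v} = (|\bar\gamma|^2 + a^2)^{1/2} \, \frac{Y}{|Y|}, \qquad
Y = \gamma + \frac1N \, \Xi\big(z,\theta,N(z_k+\theta)\big) + v, \]
and define $\gamma_{\infty,v}$ by omitting the middle term.
Trivialize $E$ by its basis.
As functions of $(z,v)$, the means $\mean{\gamma_{N,v}}$ converge
in $C^1$ to $\mean{\gamma_{\infty,v}}$.
In fact, the first derivatives of the integrands differ by $O(1/N)$
and by a term linear in $\partial_s\Xi(z,\theta,N(z_k+\theta))$
with smooth coefficients independent of $N$;
the mean of this term is $O(1/N)$, by integration by parts in $\theta$.
At $v = 0$ the function $\mean{\gamma_{\infty,v}}$ equals $\bar\gamma$
and has derivative $\mean{\Pi_\gamma}$ in $v$.
On the compact set $\{a \ge a_1/2\}$, the implicit function theorem
thus gives a unique small $v_N(z)$ with $\mean{\gamma_{N,v_N}} = \bar\gamma$,
and $v_N \to 0$ in $C^1$.
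By uniqueness $v_N = 0$ where $a \le a_1$; extend it by zero.

Now $\gamma_{N,v_N}$ is a twist, equal to $\gamma$ on $\{a \le a_1\}$
and converging uniformly to $\gamma$.
As $\partial_s\Xi \in E \cap \gamma^\perp$, its vectors $d_i$
are $d_i + o(1)$ for $i \ne k$ and $d_k + \partial_s\Xi + o(1)$ for $i = k$.
For large $N$ it has the required property.
\qed

\begin{lemma}
\label{lemma:divide}
Let $\gamma$ be a twist and $r(z,\theta)$ a smooth function with $\mean{r} = 0$.
There exists a smooth $Y(z,\theta) \in E_z$ with $\mean{Y} = 0$ and
$\gamma \cdot Y = r$, such that $Y(z,\cdot)$ depends linearly on $r(z,\cdot)$.
\end{lemma}

{\nobf Proof: }
On $\{a < a_0\}$ take $Y = r\bar\gamma/|\bar\gamma|^2$.
On $\{a > 0\}$ take
\[ Y = Y' - \Pi_\gamma \mean{\Pi_\gamma}^{-1} \mean{Y'}, \qquad
Y' = r\gamma/|\gamma|^2. \]
Patch the two solutions with a cut-off function of $a$.
\qed

\section{Approximate isometries}
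\label{sect:approx}

Fix a regular twist $\gamma$.
Let $U(z,\theta) \in E_z$ be defined by $U_\theta = X$ and $\mean{U} = 0$,
extend it by zero outside $\Sigma$, and set
\[ F^0 = f + \epsilon U. \]
As in \cite{Gunther2}, we improve this map by a finite expansion in $\epsilon$.

The functions and tensors in this section depend on $p \in K$, $z \in M$,
$\theta \in \Ss^1$ and a small $\epsilon > 0$,
and are independent of $\theta$ for $(p,z) \notin \Sigma$.
From now on, $v = O(\epsilon^m)$ means that
$\epsilon^{-m} v$ is smooth up to $\epsilon = 0$.
Substituting $\theta = z_1/\epsilon$ turns $v$ into a function on $M$,
whose partial derivatives are given by
\[ D_1 = \partial_{z_1} + \epsilon^{-1}\partial_\theta, \qquad
D_i = \partial_{z_i}. \]
Accordingly we write $Q(F)_{\alpha\beta} = D_\alpha F \cdot D_\beta F$.

A map $v$ with values in $\RR^q$ has {\it order $m$}
if $v = O(\epsilon^m)$ and $\partial_\theta v = O(\epsilon^{m+1})$.
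In this case $Dv = O(\epsilon^m)$ and each $D_i v$ has order $m$.
A symmetric tensor $R$ has {\it order $m$}
if $R = O(\epsilon^m)$ and $\partial_\theta R_{ij} = O(\epsilon^{m+1})$
for $i, j \ge 2$.
If $v$ and $v'$ have orders $m$ and $m'$
then the symmetric part of $Dv \cdot Dv'$ has order $m + m'$.

The map $F^0$ has order $0$ and $Q(F^0) - g$ has order $1$.
This follows from the identities
$|f_1 + X|^2 = |f_1|^2 + a^2$, $X \cdot f_j = 0$ and
$f_i \cdot U_j = - f_{ij} \cdot U = 0$.

\begin{lemma}
\label{lemma:approx}
Assume that $F - F^0$ has order $1$ and that $R$ has order $m \ge 1$.
For every $m' > m$ there exists $v$ of order $m$
such that $Q(F+v) - Q(F) - R$ has order $m'$.
Also, $v = 0$ for those $p$ for which $R = 0$.
\end{lemma}

{\nobf Proof: }
By iteration it suffices to consider $m' = m+1$. Write
\[ R = \epsilon^m r + O(\epsilon^{m+1}), \qquad
R_{ij} - \mean{R_{ij}} = \epsilon^{m+1} \tilde r_{ij} + O(\epsilon^{m+2}), \]
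with $r$, $\tilde r$ independent of $\epsilon$;
the $r_{ij}$ are also independent of $\theta$.
Take $v = \epsilon^m(\phi + \epsilon V)$,
with $\phi = \phi(z)$, $V = V(z,\theta)$ and $\mean{V} = 0$.
Modulo tensors of order $m+1$, the difference $Q(F+v) - Q(F)$
is twice the symmetric part of $DF^0 \cdot Dv$.
With subscripts on $f$, $U$, $\phi$ and $V$ denoting derivatives,
we must therefore solve
\begin{align}
f_i \cdot \phi_j + f_j \cdot \phi_i &= r_{ij}, \label{eq:ij} \\
(f_1 + X) \cdot \phi_j + f_j \cdot (\phi_1 + V_\theta) &= r_{1j},
\label{eq:1j} \\
f_i \cdot V_j + f_j \cdot V_i + U_i \cdot \phi_j + U_j \cdot \phi_i
&= \tilde r_{ij}, \label{eq:ijosc} \\
2 (f_1 + X) \cdot (\phi_1 + V_\theta) &= r_{11}. \label{eq:11}
\end{align}
Define $\phi = J_f^+(0,-\mean{r}/2)$ on all of $M$, so that
$f_\alpha \cdot \phi_\beta + f_\beta \cdot \phi_\alpha = \mean{r_{\alpha\beta}}$.
This gives (\ref{eq:ij}), and solves the whole problem outside $\Sigma$
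with $V = 0$.

Let $s^{(j)}$ be the primitive in $\theta$ of $r_{1j} - \mean{r_{1j}}$
with mean zero.
Equations (\ref{eq:1j}) and (\ref{eq:ijosc}) hold provided
\[ f_j \cdot V = s^{(j)} - U \cdot \phi_j, \qquad
f_{ij} \cdot V =
\tfrac12 \big( D_i s^{(j)} + D_j s^{(i)} - \tilde r_{ij} \big)
- U \cdot \phi_{ij}. \]
These conditions have a unique solution $V' \in T$, and $\mean{V'} = 0$.
Take $V = V' + V''$ with $V'' \in E$.
Since $X \perp T$, equation (\ref{eq:11}) becomes
\[ \gamma \cdot V''_\theta = \tfrac12 (r_{11} - \mean{r_{11}})
- X \cdot \phi_1 - f_1 \cdot V'_\theta. \]
The right hand side has mean zero.
Lemma \ref{lemma:divide} gives $V''_\theta$, and hence $V''$.
Both $V'$ and $V''$ vanish outside $\Sigma$,
and for each $p$ the construction is linear in $R$.
\qed

\section{Spreading the loops}
\label{sect:spread}

We use two more scales, chosen with no attempt at economy:
\[ \sigma = \epsilon^{30}, \qquad N = \sigma^{-9} = \epsilon^{-270}. \]
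By Lemma \ref{lemma:approx} there exists $F$ such that
$F - F^0$ has order $1$, $Q(F) - g = O(N^{-3})$ and $F = f$ for $p \in K_0$.
The vectors $D_\alpha F$ and $D_\alpha D_j F$ are $O(1)$,
and at $\epsilon = 0$ they are
\[ f_1 + X, \qquad f_i, \qquad f_{1j} + X_j, \qquad f_{ij}. \]
Since the twist is regular, the projections of these $q_n - 1$ vectors
on $\cO$ are independent.
The one remaining second derivative is $D_1^2 F = O(\epsilon^{-1})$,
which may well fall in their span.

We first describe the moving frame.
Take an open set $\Omega'$ with compact closure in $\Omega$
such that $\Sigma \subset K \times \Omega'$;
we work over $K \times \Omega'$, with $\epsilon$ small.
Let $P$ be the span of the $q_n - 3$ vectors
$D_\alpha F$ and $D_\alpha D_l F$, $l \ge 3$.
Write the component of $D_2^2 F$ orthogonal to $P$ as $\ell \, \bfe_2$,
with $\ell > 0$ and $|\bfe_2| = 1$.
Let $\bfe_1$ be the unit vector along the component of $D_1 D_2 F$
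orthogonal to $P$ and $\bfe_2$.
Let $\bfe_3 \in \cO$ be the unit vector orthogonal to all
$D_\alpha F$ and $D_\alpha D_j F$ which completes their projections on $\cO$
to a basis oriented like $(f_\alpha, f_{\alpha j}, f_{11})$.
The frame $\bfe_1, \bfe_2, \bfe_3$ is orthonormal and orthogonal to $P$;
the frame, $\ell$ and $1/\ell$ are $O(1)$.

Set $\epsilon_1 = \epsilon$ and $\epsilon_\alpha = 1$ for $\alpha \ge 2$.
Define the triple $B$ by
\[ B_{\alpha\beta} = \frac{\epsilon_\alpha \epsilon_\beta}{\ell}
\big( \bfe_k \cdot D_\alpha D_\beta F \big)_{k = 1,2,3},
\qquad \alpha, \beta \in \{1,2\}. \]
By construction,
\begin{equation}
\label{eq:B}
B_{11} = (\ast,\ast,W) = O(\epsilon), \qquad
B_{12} = \epsilon \, (b,b',0), \qquad B_{22} = (0,1,0),
\end{equation}
where $b, b' = O(1)$ and $b \ge c$.
Here and below, $c$ stands for positive constants independent of $\epsilon$.
Outside $\Sigma$ the map $F$ converges smoothly to $f$,
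so there $W \ge c\epsilon^2$.
On $\Sigma$ the sign of $W$ is unknown.

We now allow functions to depend on three more variables
$\xi, x, y \in \Ss^1$, and set
\[ \hat\partial_1 = \partial_x + \sigma\partial_\xi, \qquad
\hat\partial_2 = \partial_y, \qquad
\hat\partial_\alpha = 0 \quad (\alpha \ge 3). \]
Define the triple $\hat\partial^2 u$ and the strain $\hat S$
as in Section \ref{sect:loops}, with $\hat\partial$ in place of $\partial$.

\begin{lemma}
\label{lemma:cell}
There exist $u = O(\sigma^{-2})$ with values in $\RR^3$,
$w = O(\sigma^{-3})$ with values in $\RR^2$
and a symmetric matrix $\Gamma = O(\sigma^{-2})$ such that, for small $\epsilon$,
\[ \hat S_B(u,w) = \Gamma + O(\sigma), \qquad
B + \hat\partial^2 u = O(1), \qquad
\det(B + \hat\partial^2 u) \ge c\epsilon^3. \]
All three vanish outside a fixed compact subset of
$(K \smallsetminus K_0) \times \Omega'$.
The matrix $\Gamma$ is independent of $\xi, x, y$,
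and outside $\Sigma$ also of $\theta$.
\end{lemma}

{\nobf Proof: }
Intuitively, we take three steps on the way from the outside to $\Sigma$.
We bring the triple near $C^0$ on an arc of the $\xi$-circle,
then we switch the loops on in this arc,
and then we push all the negative part of $W$ underneath the loops.

Choose smooth $t_1, t_2, t_3: K \times \Omega' \to [0,1]$
with compact support in $(K \smallsetminus K_0) \times \Omega'$
such that $t_1 = 1$ near $\supp t_2$, $t_2 = 1$ near $\supp t_3$
and $t_3 = 1$ on $\Sigma$.
Choose smooth functions $\omega_1, \omega_2, \omega_3$ of $\xi \in \Ss^1$
as follows.
The function $\omega_2$ has values in $[0,1]$, is supported in a short arc
and equals $1$ on a smaller arc.
Near $\supp \omega_2$ we have $\omega_1'' = 1$.
Where $\omega_2 < 1$, the function $\omega_3''$ is a positive constant;
we scale $\omega_3$ down so that
$(e_1 + s e_3, 0, e_2) \in \cU$ for $|s| \le \sup|\omega_3''|$. Set
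\[ u^0 = \sigma^{-2} (t_1\omega_1, 0, t_3\omega_3), \qquad
C = B + \hat\partial^2 u^0, \qquad t = t_2\omega_2. \]
Thus $C$ is obtained from $B$
by adding $(t_1\omega_1'', 0, t_3\omega_3'')$ to $B_{11}$.
By (\ref{eq:B}), for small $\epsilon$ we have $C \in \cU$ near $\supp t$.
Let $u^1$, $w^1$, $G$ be the objects of Lemma \ref{lemma:loops}
evaluated at $(C,t)$, extended by zero outside $\supp t$.
They are $O(1)$.
For $u = u^0 + u^1$ we have
\[ B + \hat\partial^2 u = C + \partial^2 u^1 + O(\sigma), \qquad
\det C = \epsilon \, b \, (W + t_3\omega_3''). \]

We claim that $\det(C + \partial^2 u^1) \ge c\epsilon^3$.
Where $t = 1$ this follows from item (c) of Lemma \ref{lemma:loops}.
Where $t < 1$ it suffices, by item (b),
to check that $W + t_3\omega_3'' \ge c\epsilon^2$.
If $t_2 < 1$ then $t_3 = 0$ and we are outside $\Sigma$,
where $W \ge c\epsilon^2$.
If $\omega_2 < 1$ then $\omega_3''$ is a positive constant;
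outside $\Sigma$ we use again $W \ge c\epsilon^2$,
and on $\Sigma$ we use $t_3 = 1$ and $W = O(\epsilon)$.
This proves the claim, and with it the assertions about $B + \hat\partial^2 u$.

Let $w^2_\alpha = - u^1 \cdot \hat\partial_\alpha u^0$.
By the product rule and item (a),
\[ \hat S_B(u, w^1 + w^2) = \hat S_B(u^0,0) + \hat S_C(u^1,w^1)
= \Gamma' + O(\sigma), \]
where $\Gamma' = \hat S_B(u^0,0) + G$.
The matrix $\Gamma'$ is $O(\sigma^{-2})$ and independent of $x, y$.
Moreover $\Gamma'_{22} = 0$, since $\hat\partial_2 u^0 = 0$,
$u^0 \cdot B_{22} = 0$ and $G_{22} = 0$.
Let $\Gamma$ be the mean of $\Gamma'$ in $\xi$, and let $w^0$ be the solution,
independent of $x, y$ and with mean zero in $\xi$, of
\[ 2\sigma\partial_\xi w^0_1 = \Gamma_{11} - \Gamma'_{11}, \qquad
\sigma\partial_\xi w^0_2 = \Gamma_{12} - \Gamma'_{12}. \]
Then $w = w^0 + w^1 + w^2$ is as required.
Everything vanishes outside $\supp t_1$,
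and $\theta$ enters only through $F$.
\qed

\begin{prop}
\label{prop:step}
For every $\eta > 0$ there exists a continuous map $\tilde f: K \to \cF$ with
\[ Q(\tilde f) = Q(f) + a^2 dz_1^2, \qquad |\tilde f - f| < \eta, \qquad
\tilde f|_{K_0} = f|_{K_0}. \]
If $f(K) \subset \cE$ then we may take $\tilde f(K) \subset \cE$.
\end{prop}

{\nobf Proof: }
Take $u = (u_1,u_2,u_3)$, $w$ and $\Gamma$ from Lemma \ref{lemma:cell},
and let $w_\alpha$ and $\Gamma_{\alpha\beta}$ be zero if an index exceeds $2$.
Define $\bfu$, a vector $\bfw$ in the span of the $D_\alpha F$
and a tensor $\bfG$ by
\[ \bfu = \ell \sum_k u_k \bfe_k, \qquad
\bfw \cdot D_\alpha F = \frac{\ell^2 w_\alpha}{\epsilon_\alpha}, \qquad
\bfG_{\alpha\beta} =
\frac{\ell^2 \, \Gamma_{\alpha\beta}}{\epsilon_\alpha\epsilon_\beta}, \]
and extend them by zero to $M$.
The loops will add $N^{-2}\bfG$ to the metric, so we subtract it beforehand.
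The tensor $g - N^{-2}\bfG - Q(F)$ is $O(\epsilon^{478})$,
and therefore has order $477$.
Lemma \ref{lemma:approx} gives $v$ of order $477$ with
\begin{equation}
\label{eq:absorb}
Q(F+v) = g - N^{-2}\bfG + O(N^{-3}).
\end{equation}
Let $\hat f: M \to \RR^q$ be obtained from
\[ F + v + N^{-2}\bfu + N^{-3}\bfw \]
by substituting $\theta = z_1/\epsilon$, $\xi = \sigma N z_1/\epsilon$,
$x = N z_1/\epsilon$ and $y = N z_2$.
Under this substitution, the derivative in $z_\alpha$ corresponds to
$D_\alpha + N\epsilon_\alpha^{-1}\hat\partial_\alpha$,
which takes $O(\epsilon^m)$ to $O(\epsilon^{m-271})$.
The estimates below refer to the functions before substitution.

We first compute the metric of $\hat f$.
We have $\hat f_\alpha = D_\alpha F + A^1_\alpha + A^2_\alpha + A^3_\alpha$, where
\begin{gather*}
A^1_\alpha = N^{-1}\epsilon_\alpha^{-1}\hat\partial_\alpha\bfu, \qquad
A^2_\alpha = D_\alpha v
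+ N^{-2}(D_\alpha\bfu + \epsilon_\alpha^{-1}\hat\partial_\alpha\bfw), \\
A^3_\alpha = N^{-3} D_\alpha\bfw, \qquad
A^k_\alpha = O(N^{-k}\sigma^{-4}) \quad (k = 1,2,3).
\end{gather*}
Since $\bfu \perp P$, we have $D_\alpha F \cdot A^1_\beta = 0$ and
$D_\alpha F \cdot D_\beta\bfu = -\bfu \cdot D_\alpha D_\beta F$;
the latter vanishes if an index exceeds $2$. Hence
\[ Q(\hat f)_{\alpha\beta} = Q(F+v)_{\alpha\beta}
+ \frac{N^{-2}\ell^2}{\epsilon_\alpha\epsilon_\beta} \,
\hat S_B(u,w)_{\alpha\beta} + O(N^{-3}\sigma^{-8}), \]
where the middle term is present only for $\alpha, \beta \le 2$.
Notice that $N^{-3}\sigma^{-8} = N^{-2}\sigma$.
By Lemma \ref{lemma:cell} and (\ref{eq:absorb}),
\begin{equation}
\label{eq:error}
Q(\hat f) - g = O(N^{-2}\sigma\epsilon^{-2}) = O(\epsilon^{568}).
\end{equation}

Next we show that $\hat f$ is free, with a bound.
Outside $\supp t_1$ it converges smoothly to $f$.
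Over $K \times \Omega'$, differentiating once more gives
\[ \hat f_\alpha = D_\alpha F + O(\sigma), \qquad
\hat f_{\alpha\beta} = D_\alpha D_\beta F
+ \frac{\hat\partial_\alpha\hat\partial_\beta\bfu}{\epsilon_\alpha\epsilon_\beta}
+ O(\sigma). \]
In this list of $q_n$ vectors, multiply $\hat f_{11}$ by $\epsilon^2$
and $\hat f_{12}$ by $\epsilon$; all the vectors are then $O(1)$.
Up to $O(\sigma)$, the list consists of the given basis of $P$
and of three vectors whose components along $\bfe_1, \bfe_2, \bfe_3$
form the matrix $\ell \, (B + \hat\partial^2 u)$.
Project on the span of $P$ and the $\bfe_k$:
by Lemma \ref{lemma:cell}, the Gram determinant of the list
is at least $c\epsilon^6$.
Thus $\hat f$ is free.
By Cramer's rule, the entries of $J^+_{\hat f}$
are quotients of $O(1)$ functions by this Gram determinant,
which is itself $O(1)$
(partial and covariant derivatives differ by a fixed invertible matrix).
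Therefore, on all of $M$,
\[ |\nabla^r J^+_{\hat f}| \le C_r \, \epsilon^{-6-277r}, \qquad r \ge 0. \]

Apply Proposition \ref{prop:gunther} to $\hat f$ and $h = g - Q(\hat f)$,
with $\lambda = \epsilon^{-277}$.
By the last estimate and (\ref{eq:error}) we may take
$\Lambda = C'\epsilon^{-6}$ and $\rho = C'\epsilon^{568}$
for a constant $C'$.
Then $\lambda^2\Lambda^2\rho$ is a constant multiple of $\epsilon^2$.
For small $\epsilon$ we obtain $\tilde f: K \to \cF$ with $Q(\tilde f) = g$,
and $\tilde f - \hat f \to 0$ in $C^1$.
For $p \in K_0$ every correction vanishes, and $\tilde f = f$.
As $\epsilon \to 0$ we have, uniformly,
\[ \tilde f = f + o(1), \qquad
d\tilde f = df + X(z,z_1/\epsilon) \, dz_1 + o(1). \]

Finally, assume that $f(K) \subset \cE$,
and let $\varpi$ be the nearest point retraction
of a tubular neighborhood onto $f(M)$.
The vector $\gamma^0 - \bar\gamma$ is normal to $f$,
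so the tangential part of $X$ has length at most $|\gamma - \gamma^0|$.
Choose first $\gamma$ close to $\gamma^0$ and then $\epsilon$ small.
The map $f^{-1} \circ \varpi \circ \tilde f: M \to M$
is then $C^1$-close to the identity, hence injective,
and $\tilde f$ is an embedding.
\qed

\section{Proof of the main results}
\label{sect:main}

\begin{lemma}
\label{lemma:add}
Let $n \ge 2$ and $\eta > 0$.
Let $f: K \to \cF$, $h: K \to \cM$ and $\tau: K \to [0,+\infty)$ be continuous,
with $\tau = 0$ near a closed set $K_0$.
Then there exists a continuous map $\tilde f: K \to \cF$ with
\[ Q(\tilde f) = Q(f) + \tau h, \qquad |\tilde f - f| < \eta, \qquad
\tilde f|_{K_0} = f|_{K_0}. \]
The same holds with $\cE$ in place of $\cF$.
\end{lemma}

{\nobf Proof: }
Decompose $h$ by Proposition \ref{prop:nash}
and replace each coefficient $a$ by $\sqrt{\tau} \, a$.
Add the resulting terms one at a time, using Proposition \ref{prop:step}.
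\qed

{\nobf Proof of Theorem \ref{theo:dense}: }
Apply Lemma \ref{lemma:add} to the constant families $f$ and $h = g - Q(f)$,
with $K = [0,1]$, $K_0 = \{0\}$ and $\tau(t) = \max(0,2t-1)$.
\qed

{\nobf Proof of Theorem \ref{theo:main}: }
Let $K = [0,1]^k \times [0,1]$, with points $(s,t)$, and let $K_0 = \{t = 0\}$.
Consider $g: K \to \cM$ and $f: K_0 \to \cF$ with $Q(f) = g$ on $K_0$;
we must extend $f$ to a lift of $g$.
Proposition \ref{prop:gunther}, with $\lambda = \lambda_0$
and $h = g(s,t) - g(s,0)$, extends it to $t \le t_0$ for some $t_0 > 0$.
For $t \ge t_0$ put $f(s,t) = f(s,t_0)$.
Take $r_0 \in (0,1)$ so small that
\[ h = \frac{g - r_0^2 \, Q(f)}{1 - r_0^2} \]
is positive definite on all of $K$; for $t \le t_0$ we have $h = g$.
Let $r: [0,1] \to [r_0,1]$ be continuous,
with $r(t) = 1$ for $t \le t_0/2$ and $r(t) = r_0$ for $t \ge t_0$.
Then
\[ g = Q(rf) + (1 - r^2) h \]
on $K$.
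Lemma \ref{lemma:add}, applied to $rf$ with $\tau = 1 - r^2$, gives the lift.
The same argument works for $\cE$, which is open in $\cF$
and invariant under scaling.
Thus both maps are Serre fibrations.
The base $\cM$ is convex,
so the inclusion of each fibre is a weak homotopy equivalence.
\qed

\begin{theo}
\label{theo:coro}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n \ge 2$.
\begin{enumerate}[(a)]
\item{For $q \ge q_n + 1$, free isometric immersions satisfy the parametric
$h$-principle: $f \mapsto J_f$ is a weak homotopy equivalence from $\cF_g$
to the space of surjective bundle maps
$M \times \RR^q \to T^\ast M \oplus S^2 T^\ast M$.}
\item{For any $q$, there is a free isometric embedding of $(M,g)$ in $\RR^q$
if and only if there is a free map $M \to \RR^q$.}
\item{A free isometric embedding in $\RR^{q_n}$ exists if $M$ is a surface,
a sphere, a real projective space or a torus of dimension at most $5$;
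no smaller dimension is possible.
One in $\RR^{q_n+1}$ exists if $M$ is stably parallelizable.}
\end{enumerate}
\end{theo}

{\nobf Proof: }
Item (a) follows from Theorem \ref{theo:main} and
Proposition \ref{prop:free}(a).
For (b), assume that $\cF$ is not empty, so that $q \ge q_n \ge 2n+1$.
By Whitney's theorem the open set $\cF$ contains an embedding.
By Theorem \ref{theo:main}, $\cE_g$ is not empty.
The first part of (c) follows from (b) and Proposition \ref{prop:free}(b).
If $M$ is stably parallelizable then $T^\ast M \oplus \RR$ is trivial, and so is
\[ S^2(T^\ast M \oplus \RR) = S^2 T^\ast M \oplus T^\ast M \oplus \RR. \]
This gives a surjective bundle map with $q = q_n + 1$; apply (a) and (b).
\qed

\section{Final remarks}
\label{sect:final}

Theorem \ref{theo:dense} is false for $n = 1$, $q = 2$.
The component of a round circle in $\cF$ consists of convex curves,
and a convex curve which stays near the circle cannot be much longer than it.
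This is the rigidity which isolates the convex curves
in \cite{Little} and \cite{Saldanha}: a curve without loops cannot acquire them.
Lemma \ref{lemma:loops} shows that a second variable removes the obstruction,
even under the constraint of Gauss's equation.

We have considered only closed manifolds and Euclidean targets.
The construction gives no useful bound on the second fundamental form,
and it would be interesting to know how large the curvature
of a free isometric embedding in the critical dimension has to be.

\end{document}
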